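\documentclass[aps,floatfix,onecolumn,a4paper]{revtex4}

\usepackage{amsmath,amssymb}
\usepackage{tikz}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\AT}{\mathrm{AT}}
\newcommand{\RS}{\mathrm{RS}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{No hidden transitions in the Sherrington--Kirkpatrick model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By 1980, replica calculations had divided the phase diagram of the infinite-range
spin glass into four regions, two of them glassy. We prove that this diagram is
complete: at positive temperature the free energy is real-analytic inside each
region and singular on each boundary. Parisi's order parameter is analytic in the
temperature, the field and the overlap. We also show that the magnetization is unique
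up to sign, that the boundary between the ferromagnetic and mixed phases is a
monotone line of third-order transitions, and that the paramagnet has a singularity
at zero external field.
\end{abstract}

\maketitle

The four regions are the paramagnet, the ferromagnet, the spin glass and the mixed
phase. They are displayed in the anniversary review \cite{review} by David Sherrington
and Scott Kirkpatrick (SK) of their 1975 model \cite{SK}, in which $N$ Ising spins have
Hamiltonian $-\sum_{i<j}J_{ij}S_iS_j$, with independent Gaussian couplings of mean
$J_0/N$ and variance $1/N$. Jairo de Almeida and David Thouless (AT) \cite{AT} located
the instability of replica symmetry in 1978. Giorgio Parisi \cite{Parisi} then found
how to break the symmetry, and G\'erard Toulouse \cite{Toulouse} argued that the spin
glass ends at $J_0=1$. In 2003, Andrea Crisanti, Tommaso Rizzo and Tam\'as Temesv\'ari
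\cite{CRT} expanded Parisi's equations in series near the AT line and found a
third-order transition.

Proofs came more slowly. Put $\beta=1/T$ and $b=\beta^2$. Let $\Phi(T,J_0)$ be the limit
of $N^{-1}\E\ln\mathcal Z$, where $\mathcal Z$ is the partition function; we call it the
free energy. Let $F(\beta,h)$ be the same limit at $J_0=0$ with $h\sum_iS_i$ added to the
Boltzmann exponent. Francesco Guerra \cite{Guerra} and Michel Talagrand \cite{Talagrand}
proved Parisi's formula for $F$, and Antonio Auffinger and Wei-Kuo Chen \cite{ACunique}
proved that its minimizer, the {\bf Parisi measure}, is unique. Chen \cite{Chen} also
showed that, for $J_0>0$,
\begin{equation}\label{chen}
\Phi(T,J_0)=\max_{|m|\le1}\{F(\beta,\beta J_0m)-\beta J_0m^2/2\},
\end{equation}
and that the magnetization concentrates on the maximizers (see also \cite{Pei}).

In 2026, following Yuxin Zhou's work near $T=1$ \cite{Zhou}, Patrick Lopatto proved that
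replica symmetry holds up to the AT line $h=h_\AT(\beta)$ \cite{LAT}, and that beyond it
the Parisi measure fills an interval \cite{L0,Lh}. Yan Ru Pei \cite{Pei}, using a
criterion of Partha Dey and Taegu Kang \cite{DK}, proved that magnetization appears
exactly when $J_0>\max(1,T)$.

These results describe the glassy phases one point at a time. They leave room for further
transitions inside those phases. There $F$ was known to be once differentiable
\cite{diff}, and uniqueness of $|m|$ was known for almost all parameters \cite{Chen,DK}.
We know of no earlier proof even that the specific heat exists at every $T<1$. Our purpose
is to determine the singularities exactly.

We need the notation of the replica-symmetric solution. For $h,t>0$ and a standard Gaussian
$Z$, put
\[
Y=h+\sqrt t\,Z,\qquad \tau=\tanh Y,\qquad s=1-\tau^2,\qquad q=\E\tau^2,\qquad C=\E s^2 .
\]
The equation $t=bq$ has a unique solution $t_0$. At $t=t_0$ define
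\[
F_\RS=\E\ln2\cosh Y+\frac{(b-t)^2}{4b},\qquad \Delta=bC-1,\qquad
a_*=\frac{2\E\tau^2s^2}{\E s^3}.
\]
The AT line is $\Delta=0$. Since $F$ is even in $h$, we take $h\ge0$ in the proofs.

\medskip\noindent{\bf Theorem.} {\em Let $T>0$ and $J_0>0$.

(i) $F$ is real-analytic in $(\beta,h)$ at a point if and only if $h\neq0$ and the point is
not on the line $|h|=h_\AT(\beta)$. The function $F(\beta,0)$ of $\beta$ alone is analytic
except at $\beta=1$. In the region $0<h<h_\AT(\beta)$, and along the half-line $h=0$,
$\beta>1$, the endpoints and atoms of the Parisi measure are analytic in the parameters.
Its density between the endpoints is jointly analytic in the parameters and the overlap.

(ii) $F$ is $C^\infty$ up to the AT line ($\beta>1$) from either side. On the line
$0<a_*\le2/3$, and on its glassy side
\begin{equation}\label{cubic}
F=F_\RS-\frac{\Delta^3}{48\,b^3a_*(1-a_*)(\E s^3)^2}+O(\Delta^4).
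\end{equation}
Thus $F$ is $C^2$, but not $C^3$, across the line. Likewise $F(\beta,0)$ is $C^\infty$ on
$[1,\infty)$, and equals $\ln2+\beta^2/4-(\beta-1)^3/6+O((\beta-1)^4)$ as
$\beta\downarrow1$.

(iii) The maximizers in (\ref{chen}) are $\pm m$ for a single continuous function
$m(T,J_0)\ge0$. There is an analytic bijection $J_\AT:(0,1)\to(1,\infty)$, with negative
derivative, such that replica symmetry is broken at the effective field $\beta J_0m$ exactly
when $T<1$ and $J_0<J_\AT(T)$. The set on which $\Phi$ is not real-analytic is exactly
\[
\{T=1,\ J_0\le1\}\ \cup\ \{J_0=\max(1,T)\}\ \cup\ \{T<1,\ J_0=J_\AT(T)\},
\]
and $m$ is analytic off this set. Across the last curve, $\Phi$ is $C^2$ but not $C^3$.

(iv) For each $T<1$ there is $A>0$, defined after (\ref{ghs}), such that as $J_0\downarrow1$
\[
m^2\sim\frac{8T^3}{3A}(J_0-1)^{3/2},\qquad
\Phi(T,J_0)-\Phi(T,1)\sim\frac{8T^2}{15A}(J_0-1)^{5/2}.
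\]}

The main new statements are (i) and (iii), which the figure illustrates. The third-order
behaviour in (ii) is familiar from replica expansions \cite{CRT}. What we add is a proof that
the true free energy has such expansions, to every order. Part (iv) follows from (iii) and the
small-field law of order $h^{10/3}$, which Pei has also established \cite{Pei2}. We include a
short derivation of that law.

\begin{figure}[t]
\begin{tikzpicture}[scale=2.3]
\fill[gray!20] (0,0)--(0,1)--(1,1)..controls(1,0.5)and(1.4,0.12)..(2.4,0.05)--(2.4,0)--cycle;
\draw[->](0,0)--(2.5,0)node[right]{$J_0$};
\draw[->](0,0)--(0,1.7)node[above]{$T$};
\draw[thick](0,1)node[left]{1}--(1,1)--(1.65,1.65);
\draw[thick](1,0)node[below]{1}--(1,1);
\draw[thick](1,1)..controls(1,0.5)and(1.4,0.12)..(2.4,0.05);
\node at(0.55,1.42){paramagnet};\node at(1.9,0.85){ferromagnet};
\node at(0.45,0.62){spin glass};\node at(1.25,0.12){mixed};
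\node at(0.5,1.09){[3]};\node at(1.5,1.33){[2]};
\node at(0.82,0.3){[5/2]};\node at(1.52,0.38){[3]};
\end{tikzpicture}
\caption{{\bf The singularities of $\Phi$} (schematic). Shaded = replica symmetry broken.
Brackets give the power of the distance in the leading singular term. The value 2 is that of the
original SK solution.}
\end{figure}

We first state the results that we take from the literature. We measure overlaps in the variable
$t=b\times\text{overlap}$. For a probability measure $\mu$ on $[0,b]$, with
$\alpha(t)=\mu([0,t])$, let
\[
u_t+\tfrac12(u_{xx}+\alpha u_x^2)=0,\qquad u(b,x)=\ln2\cosh x,\qquad
\cP(\alpha)=u(0,h)-\frac1{2b}\int_0^bt\,\alpha\,dt .
\]
Then $F=\min\cP$. The function $w=u_x$ is odd in $x$, with $|w|\le1$ and $w_x>0$, and it equals
$\tanh x$ above the support of $\mu$. It and all its $x$-derivatives are bounded and continuous,
and they converge uniformly when $\mu$ converges weakly \cite{ACprop}. Let
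$dX=\alpha w(t,X)\,dt+dW$ with $X_0=h$, where $W$ is Brownian motion. Inside expectations, $w$ and
its derivatives are evaluated at $(t,X_t)$. By It\^o's formula, $M_t=w(t,X_t)$ satisfies
$dM=w_x\,dW$, and $\gamma(t)=\E w^2-t/b$ satisfies
\begin{equation}\label{gamma}
\gamma'=\E w_x^2-1/b,\qquad \gamma''=2(R-\alpha)\,\E w_x^3,\qquad
R(t):=\frac{\E w_{xx}^2}{2\E w_x^3}.
\end{equation}
For the minimizer, $\gamma$ vanishes on the support \cite{ACprop}.

From Lopatto's three preprints, and Fabio Toninelli's earlier work \cite{Toninelli}, we use the
following. For $h>0$, the set $\Delta=0$ is the graph of a smooth increasing function $h_\AT$ on
$(1,\infty)$, with $h_\AT(1+)=0$. The minimizer is the point mass at $t_0$ (at $0$ if $h=0$) unless
$\beta>1$ and $h<h_\AT(\beta)$, which for $h>0$ means $\Delta>0$ \cite{LAT,Toninelli}. In that
glassy case the support is an interval $[t_-,t_+]$ with $t_-<t_+<b$. The measure consists of a
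density smooth up to the endpoints, an atom at $t_+$ and, when $h>0$, an atom at $t_->0$. When
$h=0$ we have $t_-=0$ \cite{L0,Lh}. Hence
\begin{equation}\label{marginal}
\gamma=\gamma'=0\quad\text{on }[t_-,t_+],\qquad \alpha=R\quad\text{on }[t_-,t_+),\qquad R(t_+)<1 .
\end{equation}
The relation $\alpha=R$ goes back to Sommers and Dupont \cite{SD}.

Our plan is to treat (\ref{marginal}) as an equation in a Banach space and apply the implicit
function theorem. We do this first inside the glassy region and then at its edge. After that we
turn to zero field and to the ferromagnetic bias.

Two preliminary facts about the minimizer are needed. The first is a known analogue of the
Griffiths--Hurst--Sherman inequality \cite{L0}. The bounded function $D=w_{xx}$ solves
$D_t+\frac12D_{xx}+\alpha wD_x+3\alpha w_xD=0$, vanishes at $x=0$, and is negative at $t=b$ for
$x>0$. The strong maximum principle and Hopf's lemma on $x>0$, applied on each interval of
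continuity of $\alpha$, give
\begin{equation}\label{ghs}
w_{xx}(t,x)<0\quad(x>0),\qquad w_{xxx}(t,0)<0 .
\end{equation}
We define $A=-w_{xxx}(0,0)$ at $h=0$. Since $X_t$ has a density, (\ref{ghs}) also gives $R(t)>0$
for $t>0$.

The second fact is continuity of the endpoints. Let $(\beta_n,h_n)\to(\beta,h)$, and continue
$\alpha$ by $1$ beyond $b$. Uniqueness of the minimizer gives $\mu_n\to\mu$ weakly. So $w_n\to w$
with all $x$-derivatives, $X^n\to X$ by Gronwall's lemma, and $R_n\to R$ uniformly. We claim that
\begin{equation}\label{cont}
t_\pm^n\to t_\pm\qquad\text{whenever }R(t_+)<1,
\end{equation}
including the case $t_-=t_+$. Weak convergence gives $\limsup t^n_-\le t_-$ and
$\liminf t_+^n\ge t_+$. If $t^n_-\to t_*<t_-$ along a subsequence, then (\ref{marginal}) gives
$R=\lim\alpha_n=0$ on $(t_*,t_-)$, which is impossible. If $t_+^n\to t^*>t_+$, it gives $R=1$ on
$(t_+,t^*)$ and hence $R(t_+)=1$. This proves the claim.

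We now set up the equation near a glassy point. The unknown is $\theta=(t_-,\ell,a)$, with
$a\in C[0,1]$. With a small auxiliary parameter $\eta$, put
\[
t(\xi)=t_-+\ell\,[\xi+\eta\,\xi(1-\xi)],\qquad 0\le\xi\le1 .
\]
Let $\alpha$ be $0$ below $t_-$, $a(\xi)$ at $t(\xi)$, and $1$ above $t_+=t_-+\ell$. We do not
require $a$ to be monotone. When working on the half-line $h=0$, we fix $t_-=0$. Write $P_z$ for
convolution with $(2\pi z)^{-1/2}e^{-x^2/2z}$, and $w(\xi)$ for $w(t(\xi),\cdot)$. Let $f$ be a
polynomial in $w$ and its $x$-derivatives. The Parisi equation and the backward equation for $X$
become
\begin{align}
w(\xi)&=P_{t(1)-t(\xi)}\tanh+\int_\xi^1a(\rho)t'(\rho)\,
P_{t(\rho)-t(\xi)}[w(\rho)w_x(\rho)]\,d\rho,\label{mildw}\\
v(\xi,\zeta)&=P_{t(\zeta)-t(\xi)}f(\zeta)+\int_\xi^\zeta a(\rho)t'(\rho)\,
P_{t(\rho)-t(\xi)}[w(\rho)v_x(\rho,\zeta)]\,d\rho,\qquad \xi\le\zeta .\label{mildv}
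\end{align}
The expectation of $f$ at time $t(\zeta)$ is $e_f(\zeta)=[P_{t_-}v(0,\zeta)](h)$.

These moments are analytic in $(\theta,h,\eta)$. To see this, let $\cX_n$ be the Banach space of
complex functions of $(\xi,x)$, or of $(\xi,\zeta,x)$, whose $x$-derivatives up to order $n$ are
bounded and jointly continuous. We solve (\ref{mildw}) with $n$ large, and (\ref{mildv}) with $n$
reduced by the order of $f$. For $|\arg z|<\pi/4$, the kernel of $P_z$ and its $x$-derivative are
holomorphic in $z$ with values in $L^1$, with norms $O(1)$ and $O(|z|^{-1/2})$. The differences
\[
t(\rho)-t(\xi)=\ell(\rho-\xi)[1+\eta(1-\rho-\xi)]
\]
stay in this sector when $\ell>0$ and $\eta=0$ are given small complex increments. The right sides of
(\ref{mildw}) and (\ref{mildv}) are therefore locally bounded in $\cX_n$, and holomorphic in all their
arguments. Linearizing either equation in its unknown gives $I-L$, where
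\[
\|(L\phi)(\xi)\|_{C^n}\le c\int_\xi(\rho-\xi)^{-1/2}\|\phi(\rho)\|_{C^n}\,d\rho .
\]
Iteration gives $\|L^j\|\le(c\sqrt\pi)^j/\Gamma(1+j/2)$, so $I-L$ is invertible. By the holomorphic
implicit function theorem, $w$ and $v$ exist and are holomorphic near the data of the Parisi measure.
So is $e_f$, because the Gaussian density is holomorphic in $(t_-,h)$ with values in $L^1$ when
$t_->0$. On the half-line $h=0$ we simply evaluate at $x=0$.

For real data these are classical solutions, and $u$ is recovered from $w$ by Duhamel's formula. In
particular
\begin{equation}\label{u}
u(0,h)=[P_{t_+}\ln2\cosh](h)+\frac{b-t_+}2+\frac12\int_0^1a\,t'\,[P_{t(\xi)}w(\xi)^2](h)\,d\xi
\end{equation}
is analytic, and hence so is $\cP$. It\^o's formula still gives (\ref{gamma}). More generally it gives
$e_f(\zeta)=e_f(0)+\int_0^\zeta t'(e_{f_0}+ae_{f_1})$ for two further polynomials $f_0,f_1$. This
identity continues to complex data, so $e_f$ is analytic with values in $C^1[0,1]$.

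By (\ref{marginal}), the Parisi measure is a zero of the analytic map
\[
G(\theta;b,h,\eta)=\bigl(\gamma(t_-),\ \gamma'(t_-),\ a-R\circ t\bigr)\in\mathbb R^2\times C[0,1].
\]
On the half-line $h=0$ the first component vanishes identically, since $w$ is odd, and we omit it.
The map $R\circ t$ is analytic with values in $C^1[0,1]$, which embeds compactly in $C[0,1]$. So
$D_\theta G$ is the identity plus a compact operator, and it is invertible once it is injective.

Injectivity is the central step. We use a quantitative form of the stochastic-control argument by
which Auffinger and Chen \cite{ACunique}, and Aukosh Jagannath and Ian Tobasco \cite{JT}, proved
convexity of $\cP$. Let $\alpha$ and $\tilde\alpha$ be nonnegative profiles of the above kind, with the
same $b$ and $h$. Put $U=\int_0^b(\tilde\alpha-\alpha)M\,dt$. The process
$h+\int_0^t\tilde\alpha M\,dt'+W_t$ ends at $X_b+U$. Along it, $\tilde u$ has drift
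$\tilde\alpha(M\tilde u_x-\tilde u_x^2/2)\le\tilde\alpha M^2/2$, with equality if
$\tilde\alpha=\alpha$. Since $\E[M_t\tanh X_b]=\E M_t^2$, this gives the first inequality in
\begin{equation}\label{convex}
\frac12\int(\tilde\alpha-\alpha)\gamma\,dt+\E B(X_b,U)\ \le\ \cP(\tilde\alpha)-\cP(\alpha)\ \le\
\frac12\int(\tilde\alpha-\alpha)\tilde\gamma\,dt ,
\end{equation}
where $B(x,y)=\ln\cosh(x+y)-\ln\cosh x-y\tanh x\ge0$. The second inequality follows by exchanging the
two profiles.

Now let $\theta$ describe the Parisi measure, take $\eta=0$, and suppose that
$D_\theta G\,\dot\theta=0$. Then $G(\theta+\eps\dot\theta)=O(\eps^2)$. Replace the last component of
$\theta+\eps\dot\theta$ by the function $R\circ t$ computed at that point. This changes it by
$O(\eps^2)$ and makes it nonnegative. The resulting $\theta_\eps$ still has
$G(\theta_\eps)=O(\eps^2)$. By (\ref{gamma}), both $\gamma_\eps$ and $\gamma_\eps'$ are $O(\eps^2)$ on
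$[t_-^\eps,t_+^\eps]$. Since $\gamma_\eps''$ and $\gamma''$ are bounded on $[0,b]$, both $\gamma_\eps$ and
$\gamma$ are $O(\eps^2)$ within distance $O(\eps)$ of $[t_-,t_+]$. That neighbourhood contains the support
of $\alpha_\eps-\alpha$, whose $L^1$ norm is $O(\eps)$. Hence (\ref{convex}) gives
\begin{equation}\label{small}
\E B(X_b,U_\eps)\le\frac12\int(\alpha_\eps-\alpha)(\gamma_\eps-\gamma)\,dt=O(\eps^3).
\end{equation}
On the other hand, the signed measures $\eps^{-1}(\alpha_\eps-\alpha)\,dt$ have bounded variation and
converge weakly to
\[
\nu=\dot\alpha\,dt-a(0)\,\dot t_-\,\delta_{t_-}-(1-a(1))\,\dot t_+\,\delta_{t_+},\qquad
\dot\alpha(t(\xi))=\dot a(\xi)-a'(\xi)\frac{\dot t_-+\xi\dot\ell}{\ell},
\]
with $\dot\alpha=0$ outside $[t_-,t_+]$. So $U_\eps/\eps\to\int M\,d\nu$ boundedly. Since
$B(x,y)=\frac12y^2\sech^2x+O(|y|^3)$, dividing (\ref{small}) by $\eps^2$ shows that $\int M\,d\nu=0$
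almost surely. The variance of this random variable is
\[
\int_0^b\nu([t,b])^2\,\E w_x^2\,dt,
\]
so $\nu$ vanishes on $(0,b]$. The atom $1-a(1)$ is positive, so $\dot t_+=0$. If $h>0$, then $a(0)>0$ and
$t_->0$, so $\dot t_-=0$. If $h=0$, then $t_-$ was fixed. Finally $\dot\alpha=0$ gives $\dot a=0$. Thus
$D_\theta G$ is injective.

It follows that $G=0$ has a locally unique solution $\theta(b,h,\eta)$, and that it is analytic. For nearby
parameters the true Parisi measure, described by $a=R\circ t$, solves $G=0$. By (\ref{cont}) it lies in the
neighbourhood of uniqueness, so it is this solution. Therefore the endpoints, the atoms $a(0)$ and $1-a(1)$,
and $F=\cP$ are analytic. For analyticity in the overlap we use $\eta$, following Sigurd Angenent's device for
parabolic equations \cite{Angenent}. For fixed $\xi\in(0,1)$, the value $\alpha(t(\xi))=a(\xi)$ is analytic in
$(b,h,\eta)$. The endpoints do not depend on $\eta$, so $\partial_\eta t(\xi)=\ell\xi(1-\xi)\ne0$, and $t$ can
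replace $\eta$ as a coordinate. Hence $\alpha$ and the density $\alpha'$ are jointly analytic.

The replica-symmetric region is simpler. Where $h>0$ and $\Delta\le0$,
\begin{equation}\label{rs}
\partial_t(q-t/b)=\Delta/b-2\E\tau^2s<0\qquad\text{at }t=t_0 .
\end{equation}
So $t_0$, $F_\RS$ and $\Delta$ are analytic near every such point, including those on the AT line. Also
$F(\beta,0)=\ln2+b/4$ for $\beta\le1$. This proves all the assertions of analyticity in (i).

We turn to the shape of the AT line. Write $Y=\sigma(g+Z)$ and $m=\E\tau$. By (\ref{rs}), $(\sigma,g)$ are
analytic coordinates near the line, with $b=\sigma^2/q$. The line is the zero set of $\Psi=tC-q=q\Delta$. Clearly
$\partial_g\Psi<0$. We shall prove that $\partial_\sigma\Psi>0$ on the line.

Lopatto \cite{LAT} showed that $b(1-q)>1$ implies $k:=h/t<1$. This applies on the line, where $b\,\E s>bC=1$. The
variable $y=|Y|$ has density proportional to $e^{-y^2/2t}\cosh ky$, and the conditional mean of the sign of $Y$
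is $\tanh ky$. After weighting by $s^2$, the density is $\sech^3y$ times a decreasing function. Chebyshev's
covariance inequality therefore gives
\begin{equation}\label{cheb}
\frac{\E s^3}{C}\ge\frac{\int\sech^5y\,dy}{\int\sech^3y\,dy}=\frac34,\qquad
\frac{\E[s^2y\tanh y]}{C}\le\frac{\int y\tanh y\sech^3y\,dy}{\int\sech^3y\,dy}=\frac13 .
\end{equation}
The first bound says that $a_*\le2/3$.

Direct differentiation gives $\sigma\partial_\sigma\Psi=2tC-4t\E[Y\tau s^2]-2\E[Y\tau s]$. Apply Gaussian
integration by parts to $\tau-\tau^3/3$ and to $\tau-\tau^3/3-Ys^2$, whose derivatives are $s^2$ and
$4Y\tau s^2$. Using $tC=q$, we get $4t\E[Y\tau s^2]=q-\E[Y^2s^2]+h\E[Ys^2]$. Hence
\begin{equation}\label{psis}
\sigma\partial_\sigma\Psi=\E(\tau-Ys)^2-h\,\E[Ys^2].
\end{equation}
By (\ref{cheb}) and $k<1$, we have $h\,\E[Ys^2]\le tC/3=q/3$.

We also need a second bound on this term. Since $ys\le\tanh y$, Chebyshev's inequality gives
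$\E[Ys^2]\le\E[s\tanh y\tanh ky]\le m\,\E s$. At fixed $t$, the function $m$ is concave in $h\ge0$ and vanishes
at $0$, so $h\,\E s\le m$. Also $\Var\tau\ge(\E Z\tau)^2=t(\E s)^2$. Together these give
$h\,\E[Ys^2]\le m^2=tC-\Var\tau\le q\Var(s)/C$. Put $z=\E\tau^4/q\in(0,1)$. Then $\Var s=q(z-q)$ and
$C=1-q(2-z)$, so that
\[
z^2C-(2-z)^2\Var s=[z-(2-z)q]^2\ge0 .
\]
We have shown that
\begin{equation}\label{upper}
h\,\E[Ys^2]\le q\min\Bigl\{\frac13,\ \frac{z^2}{(2-z)^2}\Bigr\}.
\end{equation}

For the other term in (\ref{psis}), write $\tau-Ys=\tau K(\tau^2)$, where $K(z)=\sum_{n\ge1}2z^n/(4n^2-1)$.
Since $K^2$ is convex, Jensen's inequality with weight $\tau^2/q$ gives $\E(\tau-Ys)^2\ge qK(z)^2$. The power
series of $(2-z)K(z)/z$ has positive coefficients from $z^3$ onwards, so
\[
\frac{(2-z)K(z)}z\ge\frac43-\frac{2z}5-\frac{2z^2}{105}>1\qquad(0<z\le3/4).
\]
For $z\ge3/4$ it follows that $K(z)^2\ge K(3/4)^2>9/25>1/3$. Comparison with (\ref{upper}) proves that
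$\partial_\sigma\Psi>0$.

The AT line is thus an analytic curve with $dg/d\sigma>0$. On it $1/b=C$, and $C$ has negative partial
derivatives in both $\sigma$ and $g$. So $\sigma$ and $g$ are analytic functions of $\beta$ with positive
derivatives. Since $\nabla\Delta\ne0$ and the line is a smooth graph over $\beta$, we also have
$\partial_h\Delta\ne0$ at fixed $\beta$.

Along the line define $J_\AT=h/(\beta m)=g\sqrt q/m$. The last expression has positive derivative in $g$, because
$q$ does and $m$ is concave in $g$. For its dependence on $\sigma$, let $\langle\cdot\rangle$ denote the average
with weight $\tau^2/q$. Then
\[
\sigma\partial_\sigma\ln(g\sqrt q/m)=\langle r\rangle-\frac{\langle r\psi\rangle}{\langle\psi\rangle},\qquad
r(y)=\frac{2y}{\sinh2y},\qquad \psi(y)=\frac{\tanh ky}{\tanh y}.
\]
Here $r$ decreases, and $\psi$ increases because $y(\ln\psi)'=r(ky)-r(y)>0$. So the derivative is nonnegative, and
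$dJ_\AT/dT<0$. As $\beta\downarrow1$ we have $C\to1$ and $hC\le m\le h$, so $J_\AT\to1$. As $\beta\to\infty$ we have
$C\to0$. If $g$ stayed bounded, then $\sigma\to\infty$ and $\sigma^2C\to\infty$, contradicting $\sigma^2C=q$. Hence
$J_\AT\ge g\to\infty$.

To reach the edge of the glassy region we must let $\ell$ tend to zero. Take $\eta=0$, real parameters, and $a$ in
a fixed ball. The bilinear operators in (\ref{mildw}) and (\ref{mildv}) have norm $O(\sqrt\ell)$ on each $\cX_n$,
$n\ge1$. For small $\ell$, the solutions therefore exist by contraction, and they and the inverses $(I-L)^{-1}$
are bounded uniformly in $\ell$. Differentiate the equations in the parameters, using
$\partial_\ell P_{\ell\rho}=\frac\rho2P_{\ell\rho}\partial_x^2$. Each derivative of a solution solves the
linearized equation, with a source built from lower derivatives and containing no negative power of $\ell$. By
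induction, the derivatives of order $j$ are bounded in $\cX_{n-3j}$, uniformly in $\ell$. Since $n$ is arbitrary,
$G$ and (\ref{u}) are $C^j$ up to $\ell=0$ for any given $j$. We extend them to $\ell<0$ as $C^j$ maps by
higher-order reflection.

At $\ell=0$ we have $w=\tanh$, and $R\circ t$ is a constant independent of $a$. On the AT line this constant is
$a_*<1$, so (\ref{cont}) applies. Put $\bar a=\int_0^1a$. From (\ref{mildw}),
\begin{equation}\label{wexp}
w(t_-,\cdot)=\tanh+\tfrac12(1-\bar a)\ell\tanh''+O(\ell^2).
\end{equation}
Use the mean $\bar t=t_-+(1-\bar a)\ell$ of the measure as a variable in place of $t_-$, and let
$\omega=4\E\tau^2s^2$. With $q$, $C$ and $\omega$ evaluated at $t=\bar t$, (\ref{wexp}) gives
\begin{align}
\gamma(t_-)&=q-\bar t/b-(1-\bar a)\ell\,(C-1/b)+O(\ell^2),\label{e1}\\
\gamma'(t_-)&=C-1/b-(1-\bar a)\ell\,\omega+O(\ell^2).\label{e2}
\end{align}
At a point of the AT line, the derivative of $G$ in $(\bar t,\ell,a)$ is therefore triangular. Its diagonal entries
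are $-2\E\tau^2s$, $-(1-a_*)\omega$ and the identity, so it is invertible. The implicit function theorem gives a
$C^j$ solution, which by (\ref{cont}) describes the Parisi measure where $\Delta\ge0$. As $j$ is arbitrary, $F$ is
$C^\infty$ up to the line.

We can now compute the leading singular term. The quantities $\bar t-t_0$, $\ell$ and $a-a_*$ vanish on the line, so
they are $O(\Delta)$. Setting (\ref{e1}) and (\ref{e2}) to zero then gives
\begin{equation}\label{ell}
\bar t-t_0=O(\Delta^2),\qquad \ell=\frac{\Delta}{b(1-a_*)\omega}+O(\Delta^2),\qquad
\omega=2a_*\E s^3+O(\Delta^2).
\end{equation}
Contract the Parisi measure $\mu$ towards its mean by a factor $\lambda\in[0,1]$, which gives the data
$(\bar t,\lambda\ell,a)$. By (\ref{convex}),
\[
\frac{d\cP}{d\lambda}=-\frac12\int\gamma_\lambda\bigl(\bar t+\lambda(t-\bar t)\bigr)(t-\bar t)\,\mu(dt).
\]
The contraction changes $R\circ t$ by $O(\ell)$, so $\gamma''_\lambda=O(\ell)$ on the contracted support. The
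expression (\ref{e2}) vanishes at $\lambda=1$. Hence
$\gamma_\lambda'=(1-\lambda)(1-a_*)\omega\ell+O(\ell^2)$ throughout that support. The variance of $\mu$ is
$a_*(1-a_*)\ell^2+O(\ell^3)$. Integrating over $\lambda$ gives
\[
\cP|_{\lambda=0}-F=\tfrac1{12}\,a_*(1-a_*)^2\omega\,\ell^3+O(\ell^4).
\]
Among point masses $\cP$ is stationary at $t_0$, so $\cP|_{\lambda=0}=F_\RS+O(\Delta^4)$. Substituting (\ref{ell})
proves (\ref{cubic}).

The same argument works at $\beta=1$ on the half-line $h=0$. There $R(0)=0$, and (\ref{wexp}) gives
$\gamma'(0)=1-1/b-2(1-\bar a)\ell+O(\ell^2)$. The derivative of $G$ in $(\ell,a)$ at $(0,0)$ is again triangular and
invertible. So $F(\beta,0)$ is smooth up to $\beta=1$, with $\ell=(b-1)/2+O((b-1)^2)$ and $a=O(\ell)$. Since $F$ is
a minimum, it may be differentiated at fixed $\alpha$:
\begin{equation}\label{energy}
\partial_bF=\frac1{2b^2}\int_0^bt\,\alpha\,dt .
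\end{equation}
Here this equals $\frac14-\frac1{16}(b-1)^2+O((b-1)^3)$. Integration completes the proof of (ii).

To finish (i), we show that $F$ is singular at every point $(\beta,0)$. The case $\beta=1$ has just been done. Let
$\beta>1$ and $h\downarrow0$, so that $t=t_-\to0$ by (\ref{cont}). Put
$c_j=\partial_x^jw(0,h)=\E\,\partial_x^jw(t,h+\sqrt tZ)$. Then $c_0=\partial_hF$, which we again call $m$. By oddness
and continuity, $m=hc_1+O(h^3)$, $c_1\to1/\beta$, $c_2=O(h)$ and $c_3\to-A$. At time $t_-$, (\ref{marginal}) says that
$\E w^2=t\,\E w_x^2$ and $\E w_x^2=1/b$. Expanding in Hermite polynomials, we obtain
\[
m^2=\tfrac12t^2c_2^2+\tfrac13t^3c_3^2+O(t^4),\qquad
1/b=c_1^2+tc_2^2+\tfrac12t^2c_3^2+O(t^3),
\]
where the remainders are controlled by $\sup|\partial_x^4w|$. Hence $m^2\sim A^2t^3/3$, and
\begin{equation}\label{law}
1-\beta m/h\sim\tfrac14bA^2t^2\sim\tfrac14b\,(3A)^{2/3}m^{4/3}.
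\end{equation}
So $\partial_hF-h/\beta$ is of exact order $h^{7/3}$, and $F$ is not analytic.

For $\beta<1$ the singularity is subtler. Suppose that $F$ were analytic at $(\beta,0)$. By (\ref{energy}),
$\partial_bF=(1-q^2)/4$, so $q^2$ would be even and analytic in $h$. The equation $t=bq$ gives $q\sim h^2/(1-b)$.
Therefore $\sigma=\sqrt{bq}$ would extend from $h>0$ to an odd analytic function with nonzero derivative at $0$.
Then $g=h/\sigma$ would be an even analytic function of $\sigma$, with real Taylor coefficients. For small $\sigma>0$
the equation $t=bq$ reads
\[
\frac{\sigma^2}b=\int_0^\infty\tanh^2(\sigma z)\,p(z)\,dz,\qquad
p(z)=\frac{e^{-(z-g)^2/2}+e^{-(z+g)^2/2}}{\sqrt{2\pi}} .
\]
It continues to all small $\sigma$ with positive real part. Let $\sigma$ tend to $i\eps$, and then to $-i\eps$. The
left side has the same limit in both cases. So does $g$, and its limit is real. The poles of the integrand approach the
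positive axis from opposite sides. The two limits of the right side are therefore the integrals of
$-\tan^2(\eps z)p(z)$ along $\arg z=-\pi/8$ and along $\arg z=\pi/8$. By the residue theorem their difference is
\[
-\frac{2\pi i}{\eps^2}\sum_{n\ge0}p'\Bigl(\frac{\pi(n+1/2)}{\eps}\Bigr).
\]
For small $\eps$ every term of the sum is negative, so the difference is not zero. This contradiction completes (i).

Finally we restore the ferromagnetic bias. By (i) and (ii), $F$ is $C^2$ for $h>0$. Freezing the minimizer at one value
of $h$ gives an upper bound for $F$ at all other values, with equality at that one. Together with (\ref{ghs}) this yields
\begin{equation}\label{strict}
\partial_h^2F\le w_x(0,h)<w(0,h)/h=\partial_hF/h .
\end{equation}
So $\chi(h)=\partial_hF/h$ has a strictly negative derivative, and it tends to $0$ as $h\to\infty$. As $h\downarrow0$ it
tends to the zero-field value of $w_x(0,0)$. That value is $1$ for $T\ge1$, and is $T$ for $T<1$ by (\ref{marginal}).

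In terms of $h=\beta J_0m$, the function maximized in (\ref{chen}) has derivative $h[\chi(h)-T/J_0]$. Its nonnegative
maximizer is therefore unique, and so continuous in the parameters. For $J_0\le\max(1,T)$ it is $0$, in agreement with
\cite{Pei}, and then $\Phi=F(\beta,0)$. Otherwise it is the root of $\chi(h)=T/J_0$, which has $\partial h/\partial J_0>0$.
For $T<1$ this root crosses $h_\AT$ exactly at $J_0=J_\AT(T)$. By (i), (\ref{strict}) and the implicit function theorem, $m$
and $\Phi$ are analytic off the set in (iii).

Each part of that set is singular. On $T=1$, $J_0\le1$, this follows from (ii). On $J_0=\max(1,T)$ it holds because
$\partial\Phi/\partial J_0=\beta m^2/2$ vanishes on one side only. Near $J_0=J_\AT(T)$, replace $F$ by $F_\RS$ in
(\ref{chen}). By (\ref{strict}) the nearby maximum is nondegenerate, so its value is analytic. On the glassy side, restoring
$F$ moves the maximizer by $O(\Delta^2)$. It changes the value by the cubic term of (\ref{cubic}), up to $O(\Delta^4)$, and the
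change is smooth up to the curve. Since $\partial\Delta/\partial J_0\ne0$, the function $\Phi$ is $C^2$ but not $C^3$ there.
This proves (iii). For (iv), put $\beta m/h=1/J_0$ in (\ref{law}) and integrate $\partial\Phi/\partial J_0=\beta m^2/2$. The
theorem is proved.

Two consequences are immediate. In a nonzero field, the specific heat and the susceptibility, defined as second derivatives of
$F$, exist at every positive temperature and are continuous across the AT line. Also, the central limit theorem of Dey and Kang
\cite{DK} for the free energy assumes that (\ref{chen}) has exactly two maximizers $\pm m\neq0$. It therefore holds at every
point with $J_0>\max(1,T)$.

In conclusion, marginal stability turns Parisi's variational problem into a Fredholm equation, and convexity makes that equation
nondegenerate. The lines drawn from replica theory are therefore the only singularities of the SK free energy in the plane of
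temperature and bias. We have not treated $T=0$, and we make no claim that the expansions at the edge of the glassy region
converge.

\end{document}
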